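\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{df}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Par}{\mathcal{P}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\DeclareMathOperator{\tr}{tr}
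\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title{Persistence of Flats and the Local Hopf Problem\\ for Locally Symmetric Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study whether a locally symmetric metric of compact type and rank $r\geq2$ can be approximated by metrics of positive sectional curvature, as is now known to happen on $S^2\times S^2$. We show that this is impossible whenever the root system has no component of type $C$ or $BC$ and the fundamental group contains a regular element. In fact, every non-negatively curved metric in a $C^2$-neighbourhood contains a totally geodesic flat $r$-torus. The obstruction does not depend on the parity of the dimension. Every irreducible compact symmetric space of odd dimension and higher rank has orientable quotients with cyclic fundamental group to which it applies, and it covers all quotients of $\SU(3)/\SO(3)$ whose Killing fields commute.
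\end{abstract}

\tableofcontents

\section{Preliminaries}
\subsection{Introduction}

This paper is concerned with the non-negatively curved metrics near a compact locally symmetric space of higher rank, and in particular with what happens to its flat tori. Our aim is to exclude positive sectional curvature on a full neighbourhood of the symmetric metric, with no assumption on how the nearby metrics depend on a parameter.

Hopf's question about $S^2\times S^2$ is traditionally extended to all compact symmetric spaces of rank at least two, see \cite{Wil}. Its local version asks whether the symmetric metric is a limit of positively curved metrics. We call this the \emph{local Hopf problem}. For products it was raised by Bourguignon, Deschamps and Sentenac \cite[\S7.2]{BDS}, who excluded analytic deformations in the absence of Killing fields. Berger \cite{Ber} and Strake \cite{Str} showed that the curvature along a flat torus cannot be increased to first order.

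Recent work has shown that the first order obstruction can be overcome. Brendle and Hung \cite{BH} found a positively curved metric on $S^2\times S^2$, and further products of spheres followed \cite{GFL1,GFL2,LP}. Burago and Qiu \cite{BQ} proved that the round product on $S^2\times S^2$ is itself a limit of positively curved metrics. They also proved that a product of two $2$-spheres without Killing fields has a $C^{12}$-neighbourhood containing no such metric. This is the earlier result closest to ours, and its proof depends on the product structure. For irreducible locally symmetric manifolds of higher rank, the only neighbourhood statements we know of are those implied by Synge's theorem \cite{Syn}, which gives nothing for orientable manifolds of odd dimension. The rest of Section \ref{sec1} fixes notation and collects the standard facts we need.

In Section \ref{sec2} we consider a maximal flat $F$ of a compact symmetric space $(M,g_0)$ and decompose its normal fields into Fourier modes. Two kinds of modes play a special role: the restrictions of Killing fields and the parallel fields. The latter occur only for root systems with a component of type $C$ or $BC$ (Lemma \ref{modes}). To each metric $C^2$-close to $g_0$ we then attach a torus close to $F$ (Proposition \ref{gauge}). It is not a minimal torus in general, since the equation $H=0$ has to be altered on finitely many modes.

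Section \ref{sec3} contains the main step. Suppose that the nearby metric has non-negative curvature and is invariant under a group which translates $F$ and fixes none of the special modes. We prove that the torus is then totally geodesic and flat (Theorem \ref{main}). We compare two estimates for the curvature along the torus. The Gauss equation bounds it from above, because a torus has no metric of positive scalar curvature. The Codazzi equation bounds it from below, because the planes obtained by tilting a tangent plane have non-negative curvature as well. Optimizing over tilted planes is a device from the constructions in \cite{BH,LP}, and we use it here in the opposite direction. That an obstruction would require more than the persistence of a minimal torus is pointed out in \cite{Min}.

Section \ref{sec4} deals with the local Hopf problem. If the root system has no component of type $C$ or $BC$, there is one $C^2$-neighbourhood of $g_0$ in which no positively curved metric is invariant under any regular element of the isometry group (Theorem \ref{regular}). This solves the problem for every quotient whose fundamental group contains such an element (Corollary \ref{quotients}). We obtain examples with fundamental group $\Z_p$, for all large primes $p$, covered by any given irreducible space of odd dimension and higher rank (Theorem \ref{odd}). In dimension five we treat all quotients of the Wu manifold $\SU(3)/\SO(3)$ with commuting Killing fields (Theorem \ref{wu}). We do not solve the problem for the simply connected spaces themselves. There our results only restrict the symmetries of a positively curved approximation (Corollary \ref{ebin}).
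\label{sec1}

\subsection{Curvature along submanifolds}

All metrics are smooth. We put $R(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}$ and $R(X,Y,Z,V)=g(R(X,Y)Z,V)$, so that $\sec(X,Y)=R(X,Y,Y,X)$ for orthonormal $X,Y$.

Let $\Sigma^r\subset(M^n,g)$ be a submanifold with induced metric $h$, second fundamental form $\II$ and mean curvature $H=\tr_h\II$. Given an orthonormal tangent frame $\varepsilon_1,\dots,\varepsilon_r$, set
\[
\kappa:=\sum_{a\neq b}\sec(\varepsilon_a,\varepsilon_b),
\]
where $\sec$ is the curvature of $M$. The equations of Gauss and Codazzi give
\begin{align}
\scal_h&=\kappa+|H|^2-|\II|^2,\label{gauss}\\
(R(X,Y)Z)^\perp&=(\nabla_X\II)(Y,Z)-(\nabla_Y\II)(X,Z).\label{codazzi}
\end{align}

\begin{lemma}\label{gradient}
If $0\leq\sec\leq K$ on $M$, then $|(R(X,Y)Z)^\perp|^2\leq c(n)K\kappa$ for all unit vectors $X,Y,Z$ tangent to $\Sigma$.
\end{lemma}
\begin{proof}
Write $C(X,Y,Z)=(R(X,Y)Z)^\perp$. Let $X,Y$ be orthonormal and let $N$ be a unit normal. The quadratic polynomial $s\mapsto R(X,Y+sN,Y+sN,X)$ is non-negative, so
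\[
g(C(X,Y,X),N)^2\leq\sec(X,N)\sec(X,Y)\leq K\kappa.
\]
Polarizing in $X$, we obtain a bound for $D(X,Z;Y):=C(X,Y,Z)+C(Z,Y,X)$. By the first Bianchi identity, $3C(X,Y,Z)=D(X,Z;Y)-D(Y,Z;X)$.
\end{proof}

A torus admits no metric of positive scalar curvature \cite{SY,GL}. We use this theorem in the following form.

\begin{lemma}\label{weight}
Let $h_j$ be metrics on the torus $T^r$, $r\geq 2$, which converge in $C^1$ to a flat metric and satisfy $\scal_{h_j}\to0$ uniformly. Then there are functions $\phi_j>0$ with $\phi_j\to1$ uniformly and
\[
\int\scal_{h_j}\phi_j^2\,d\mathrm{vol}_{h_j}\leq0.
\]
\end{lemma}
\begin{proof}
For $r=2$ take $\phi_j=1$ and apply the Gauss--Bonnet theorem. For $r\geq3$ let $\phi_j>0$ be the first eigenfunction of the conformal Laplacian of $h_j$, normalized by $\max\phi_j=1$. Its eigenvalue $\mu_j$ is non-positive, since otherwise $\phi_j^{4/(r-2)}h_j$ would have positive scalar curvature. This gives the inequality. Moreover $|\mu_j|\leq\max|\scal_{h_j}|$, so $\Delta_{h_j}\phi_j\to0$ uniformly. By the $W^{2,p}$-estimates, every subsequence of $(\phi_j)$ has a further subsequence converging in $C^1$ to a harmonic function with maximum $1$. That function is the constant $1$.
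\end{proof}

\subsection{Review of compact symmetric spaces and their flats}

We refer to \cite[Chapters V, VII and X]{Hel} for this subsection. From now on $(M,g_0)$ is a compact simply connected symmetric space of rank $r\geq2$. We write $M=G/K$, where $G$ is the identity component of the isometry group and $K$ is the stabilizer of a point $o$. The group $K$ is connected. Norms of tensors on $M$ are taken with respect to $g_0$ and its Levi-Civita connection, so they are invariant under the isometries of $g_0$.

Let $\fg=\fk\oplus\fp$ be the Cartan decomposition, $\fa\subset\fp=T_oM$ a maximal abelian subspace, and $\fm$ the centralizer of $\fa$ in $\fk$. The \emph{maximal flat} $F=\Exp\fa\cong\fa/\Lambda$ is an embedded totally geodesic flat torus. We identify vectors in $\fa$ with parallel vector fields on $F$, and $\fa$ with $\fa^*$ by means of $g_0$. The positive restricted roots $\beta\in\Delta^+$ give decompositions
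\[
\fp=\fa\oplus\bigoplus_{\beta\in\Delta^+}\fp_\beta,\qquad \fk=\fm\oplus\bigoplus_{\beta\in\Delta^+}\fk_\beta.
\]
Accordingly, the normal bundle of $F$ is a sum $\nu=\bigoplus\nu_\beta$ of parallel flat subbundles. For $X,Y\in\fa$ and $v\in\nu_\beta$ we have
\begin{equation}\label{curv}
R(X,Y)=0,\qquad R(v,X)Y=\beta(X)\beta(Y)\,v.
\end{equation}

For $v\in\fp_\beta$ let $\bar v$ be the parallel normal field along $\Exp\colon\fa\to F$ with value $v$ at the origin. There is an isomorphism $v\mapsto v'$ from $\fp_\beta$ to $\fk_\beta$ such that the Killing fields of $v$ and $v'$ take the values
\begin{equation}\label{killing}
\cos\beta(X)\,\bar v\qquad\text{and}\qquad\sin\beta(X)\,\bar v
\end{equation}
at $\Exp X$. The Killing fields of $\fm\oplus\fa$ are tangent to $F$. For every root $\alpha$ the lattice $\Lambda$ contains the vector $H_\alpha=2\pi\alpha/|\alpha|^2$, and
\begin{equation}\label{lattice}
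\beta(H_\alpha)=\pi\, n(\beta,\alpha),\qquad n(\beta,\alpha):=2\langle\beta,\alpha\rangle/|\alpha|^2\in\Z.
\end{equation}

When we speak of components of type $C$ or $BC$, we include $A_1=C_1$, $BC_1$ and $B_2=C_2$. The irreducible spaces with such a root system are the spaces of rank one, the Hermitian symmetric spaces, the quaternionic Grassmannians and the groups $\Sp(n)$.

\section{Tori near a Maximal Flat}\label{sec2}
\subsection{Fourier decomposition of the normal bundle}

Let $\Lambda^*=\{\mu\in\fa^*:\mu(\Lambda)\subset2\pi\Z\}$. By \eqref{killing}, the sections $e^{\pm i\beta}\bar v$, $v\in\fp_\beta$, are well defined on $F$. Hence $2\beta\in\Lambda^*$, and the sections $e^{i\beta}\bar v$ trivialize $\nu_\beta\otimes\C$. Fourier expansion on $F$ therefore gives an orthogonal decomposition
\[
L^2(\nu\otimes\C)=\bigoplus_{\beta\in\Delta^+}\ \bigoplus_{\lambda\in\beta+\Lambda^*}E_{\beta,\lambda},\qquad E_{\beta,\lambda}:=\{e^{i\lambda}\bar v:v\in\fp_\beta\otimes\C\}.
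\]
On $E_{\beta,\lambda}$ the operator $\nabla_X$, $X\in\fa$, is multiplication by $i\lambda(X)$. An isometry of $g_0$ which preserves $F$ and acts on it by a translation preserves every $E_{\beta,\lambda}$.

\begin{df}
We denote by $\K$ the space of real sections in $\bigoplus_\beta(E_{\beta,\beta}\oplus E_{\beta,-\beta})$, and by $\Par$ the space of parallel sections of $\nu$. The elements of $\K\oplus\Par$ are called \emph{resonant} normal fields.
\end{df}

\begin{lemma}\label{modes}
The resonant fields have the following properties.
\begin{enumerate}
\item[a)] Taking normal parts of Killing fields along $F$ defines an isomorphism $\fg/(\fm\oplus\fa)\to\K$.
\item[b)] If $\lambda=c\beta\in\beta+\Lambda^*$ and $|c|\leq1$, then $E_{\beta,\lambda}\subset(\K\oplus\Par)\otimes\C$.
\item[c)] If the root system has no component of type $C$ or $BC$, then $\Par=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
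Part a) is \eqref{killing}. For b), evaluate $(c-1)\beta\in\Lambda^*$ on $H_\beta$. By \eqref{lattice} we get $c\in\Z$, so $c\in\{0,\pm1\}$.

If $\nu_\beta$ has a non-zero parallel section, then $\beta\in\Lambda^*$, and \eqref{lattice} shows that all the integers $n(\beta,\alpha)$ are even. Under the hypothesis of c), the component containing $\beta$ is reduced and has rank at least two. It contains a root $\alpha$ with $|\alpha|\geq|\beta|$ which is neither proportional nor orthogonal to $\beta$. Indeed, this fails only if $\beta$ is long and non-proportional long roots are mutually orthogonal, which characterizes type $C$. For such an $\alpha$ we have $n(\beta,\alpha)=\pm1$, a contradiction.
\end{proof}

\subsection{A Gauge for Nearby Tori}

Let $g$ be a metric close to $g_0$ and $u$ a small section of $\nu$. The map $f_u(x)=\exp^{g_0}_xu(x)$ embeds $F$ as a torus $F_u\subset M$, and we put $h=f_u^*g$. Let $P$ be the isomorphism from $\nu$ to the $g$-normal bundle of $F_u$ given by $g_0$-parallel transport along $s\mapsto\exp^{g_0}_x(su(x))$, followed by $g$-orthogonal projection. We pull back the second fundamental form of $F_u\subset(M,g)$ to
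\[
B=B(g,u):=P^{-1}\II(df_u\,\cdot\,,df_u\,\cdot\,),
\]
which is a section of $\mathrm{Sym}^2\fa^*\otimes\nu$ over $F$.

Put $e_\beta=\beta/|\beta|$. Let $\Pi_\beta$ be the $L^2$-orthogonal projection onto the sum of those $E_{\beta,\lambda}$ for which $\lambda\notin\R\beta$ and $|\lambda|\leq|\beta|$. This set of frequencies is finite and symmetric about $0$, so $\Pi_\beta$ is a real operator of finite rank. For a section $S$ of $\mathrm{Sym}^2\fa^*\otimes\nu$ we define
\[
\Pi S:=\sum_{\beta\in\Delta^+}\Pi_\beta\big(S(e_\beta,e_\beta)\big).
\]

\begin{prop}\label{gauge}
To every metric $g$ sufficiently $C^2$-close to $g_0$ one can assign a smooth section $u_g$ of $\nu$ with the following properties.
\begin{enumerate}
\item[a)] If $g\to g_0$ in $C^2$, then $u_g\to0$ in $C^2$.
\item[b)] Let $\Gamma$ be a group of isometries of both $g_0$ and $g$, which preserves $F$ and acts on it by translations. Then $u_g$ and $B=B(g,u_g)$ are $\Gamma$-invariant. If $\Gamma$ fixes no non-zero element of $\K$, then
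\begin{equation}\label{gaugeeq}
\tr_hB=\Pi B.
\end{equation}
\end{enumerate}
\end{prop}
\begin{proof}
Let $\pr$ be the $L^2$-orthogonal projection onto $\K$ and fix $p>r$. We shall solve
\begin{equation}\label{modified}
\mathcal G(g,u):=\tr_hB(g,u)-\Pi B(g,u)+\pr u=0,\qquad u\in W^{2,p}(\nu).
\end{equation}
The tensor $B$ has the form $a\cdot\nabla^2u+b$. Here $a$ is a smooth function of $(x,u,\nabla u)$ and the value of $g$ at $f_u(x)$, while $b$ is a smooth function of $(x,u,\nabla u)$ and the $1$-jet of $g$ at $f_u(x)$. Since $W^{2,p}\subset C^1$, the map $\mathcal G\colon C^2\times W^{2,p}\to L^p$ is continuous near $(g_0,0)$ and differentiable in $u$, with derivative depending continuously on $(g,u)$. Clearly $\mathcal G(g_0,0)=0$.

Since $F$ is totally geodesic, the derivative of $B(g_0,\cdot)$ at $0$ in the direction $w$ is
\[
(X,Y)\mapsto\nabla^2_{X,Y}w+R(w,X)Y.
\]
By \eqref{curv} this equals $(\beta\otimes\beta-\lambda\otimes\lambda)w$ for $w\in E_{\beta,\lambda}$. Therefore $D_u\mathcal G(g_0,0)$ acts on $E_{\beta,\lambda}$ as multiplication by
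\[
\begin{cases}
1,&\lambda=\pm\beta,\\
\lambda(e_\beta)^2-|\lambda|^2,&\lambda\notin\R\beta\text{ and }|\lambda|\leq|\beta|,\\
|\beta|^2-|\lambda|^2,&\text{otherwise.}
\end{cases}
\]
None of these numbers vanishes. The operator is a compact perturbation of the Laplacian $W^{2,p}\to L^p$, so it is an isomorphism. The implicit function theorem gives a solution $u_g$ of \eqref{modified}, which is unique in a fixed small ball of $W^{2,p}$ and tends to $0$ in $W^{2,p}$ as $g\to g_0$.

Write \eqref{modified} as $(\tr_ha)\cdot\nabla^2u=-\tr_hb+\Pi B-\pr u$ and let $\theta=1-r/p$. As $g\to g_0$, we have $u_g\to0$ in $C^{1,\theta}$. The coefficients on the left therefore converge in $C^{0,\theta}$ to those of the Laplacian. The right-hand side tends to $0$ in $C^{0,\theta}$: for the first term this holds because $g\to g_0$ in $C^2$, and for the other two because $\Pi$ and $\pr$ have finite rank. The Schauder theory for elliptic systems shows that $u_g$ is smooth and that $u_g\to0$ in $C^{2,\theta}$. This proves a).

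The group $\Gamma$ in b) preserves the ball and commutes with $\Pi$, $\pr$ and $B(g,\cdot)$. By uniqueness, $u_g$ is invariant, and hence so are $B$ and $\pr u_g\in\K$. Under the last hypothesis $\pr u_g=0$, and \eqref{modified} reduces to \eqref{gaugeeq}.
\end{proof}

\section{Non-Negative Curvature and the Persistence of Flats}\label{sec3}

In this section we show that non-negative curvature forces the second fundamental form of the torus just constructed to vanish. The precise statement is as follows.

\begin{theorem}\label{main}
Let $(M,g_0)$ be a compact simply connected symmetric space of rank $r\geq2$, and let $F$ be a maximal flat. There is an $\epsilon>0$ with the following property. Let $\Gamma$ be a group of isometries of $g_0$ which preserves $F$, acts on it by translations, and fixes no non-zero resonant normal field. If $g$ is a $\Gamma$-invariant metric with
\[
\|g-g_0\|_{C^2}<\epsilon\qquad\text{and}\qquad\sec_g\geq0,
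\]
then $F_{u_g}$ is a totally geodesic flat $r$-torus in $(M,g)$.
\end{theorem}

\begin{rem}
The constant $\epsilon$ does not depend on $\Gamma$. Since all maximal flats are congruent, it does not depend on $F$ either.
\end{rem}

The proof is by contradiction and occupies the next three propositions. Suppose that $g_j\to g_0$ in $C^2$, that each $g_j$ has non-negative curvature and is invariant under a group $\Gamma_j$ as in the theorem, and that $B_j:=B(g_j,u_{g_j})$ is not identically zero. We write $f_j,h_j,P_j,\kappa_j,H_j,\II_j$ for the data of the corresponding tori, and put
\[
t_j:=\|B_j\|,\qquad S_j:=B_j/t_j.
\]
Here and below $\|\cdot\|$ is the $L^2$-norm. Norms, traces, integrals and covariant derivatives without an index refer to the flat geometry of $F$ and $\nu$.

By Proposition \ref{gauge} a), we have $h_j\to g_0|_F$ in $C^1$ and $B_j\to0$ uniformly. In particular $t_j\to0$. Use $df_j$ and $P_j$ to pull back to $F$ the metrics and connections of the tangent and normal bundles of the tori, as well as the curvature tensor of $g_j$. All of these converge uniformly to the corresponding objects of $F\subset(M,g_0)$.

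For a section $S$ of $\mathrm{Sym}^2\fa^*\otimes\nu$ and an orthonormal basis $e_1,\dots,e_r$ of $\fa$ we set
\begin{align*}
dS(X,Y,Z)&:=(\nabla_XS)(Y,Z)-(\nabla_YS)(X,Z),\\
\rho(S)(X)&:=\sum_{b}dS(X,e_b,e_b)=\nabla_X\tr S-(\dv S)(X).
\end{align*}
A subscript $\beta$ denotes the component in $\nu_\beta$. The Codazzi equation \eqref{codazzi} now reads
\begin{equation}\label{Cj}
C_j:=P_j^{-1}\big(R^{g_j}(df_j\,\cdot\,,df_j\,\cdot\,)df_j\,\cdot\,\big)^\perp=dB_j+o(1)|B_j|,
\end{equation}
where $o(1)$ tends to zero uniformly on $F$.

\begin{prop}\label{limit}
A subsequence of $(S_j)$ converges weakly in $H^1$ and strongly in $L^2$. Its limit $S$ satisfies $\|S\|=1$, and
\begin{equation}\label{constraints}
\tr S=\Pi S,\qquad S(X,Y)\perp\K\oplus\Par\quad\text{for all }X,Y\in\fa.
\end{equation}
Along this subsequence,
\begin{equation}\label{upper}
\limsup_{j\to\infty}\ t_j^{-2}\int_F\kappa_j\ \leq\ \|S\|^2-\|\tr S\|^2.
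\end{equation}
\end{prop}
\begin{proof}
By \eqref{gauss} we have $\scal_{h_j}\to0$ uniformly, so Lemma \ref{weight} applies and gives
\[
\int\kappa_j\phi_j^2\,d\mathrm{vol}_{h_j}\leq\int\big(|\II_j|^2-|H_j|^2\big)\phi_j^2\,d\mathrm{vol}_{h_j}.
\]
The density of $\phi_j^2\,d\mathrm{vol}_{h_j}$ tends uniformly to $1$, and $\kappa_j\geq0$. Hence
\begin{equation}\label{upperj}
t_j^{-2}\int_F\kappa_j\leq\|S_j\|^2-\|\tr S_j\|^2+o(1)\leq1+o(1).
\end{equation}
The curvatures of the $g_j$ are uniformly bounded. It follows from Lemma \ref{gradient}, \eqref{Cj} and \eqref{upperj} that $\|dS_j\|$ is bounded.

By \eqref{gaugeeq}, the sections $\tr_{h_j}S_j=\Pi S_j$ form a bounded sequence in a finite-dimensional space of smooth sections. Since $h_j\to g_0|_F$ in $C^1$, this implies
\[
\|\nabla\tr S_j\|\leq c+o(1)\|\nabla S_j\|
\]
for some constant $c$. The connections on $F$ and $\nu$ are flat, so integration by parts gives
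\[
\|\nabla S_j\|^2=\tfrac12\|dS_j\|^2+\|\dv S_j\|^2.
\]
Moreover $\dv S_j=\nabla\tr S_j-\rho(S_j)$, and $\rho(S_j)$ is a contraction of $dS_j$. Absorbing the term $o(1)\|\nabla S_j\|$, we find that $(S_j)$ is bounded in $H^1$. Rellich's theorem provides the subsequence. The relations $\|S\|=1$, $\tr S=\Pi S$ and \eqref{upper} follow by passing to the limit.

Finally, $\Gamma_j$ acts on $F$ by translations, so each normal field $S_j(X,Y)$ is $\Gamma_j$-invariant. Its projection to $\K\oplus\Par$ is invariant too, and therefore zero. The same then holds for $S(X,Y)$.
\end{proof}

The next proposition uses the curvature of planes which are not tangent to the tori.

\begin{prop}\label{tilt}
The limit $S$ satisfies
\begin{equation}\label{soft}
dS_\beta(X,Y,X)=0\qquad\text{for all }\beta\in\Delta^+,\ X\in\ker\beta,\ Y\in\fa,
\end{equation}
and
\begin{equation}\label{stiff}
\sum_{\beta\in\Delta^+}\frac{2}{|\beta|^2}\,\|\rho(S)_\beta\|^2\ \leq\ \|S\|^2-\|\tr S\|^2.
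\end{equation}
\end{prop}
\begin{proof}
Fix an orthonormal basis $e_1,\dots,e_r$ of $\fa$. Let $\varepsilon_1,\dots,\varepsilon_r$ be the $g_j$-orthonormal frame obtained from $df_j(e_1),\dots,df_j(e_r)$ by the Gram--Schmidt process. Fix $a\neq b$ and smooth sections $v,w$ of $\nu$, and put
\[
V=\varepsilon_a+t_jP_jv,\qquad W=\varepsilon_b+t_jP_jw.
\]
We expand the inequality $R^{g_j}(V,W,W,V)\geq0$ in powers of $t_j$. The constant term is $\sec_{g_j}(\varepsilon_a,\varepsilon_b)$. The linear term is
\[
2t_j\Big(g_j\big(R^{g_j}(\varepsilon_a,\varepsilon_b)\varepsilon_b,P_jv\big)-g_j\big(R^{g_j}(\varepsilon_a,\varepsilon_b)\varepsilon_a,P_jw\big)\Big).
\]
The coefficient of $t_j^2$ converges uniformly to
\[
R(v,e_b,e_b,v)+R(e_a,w,w,e_a)+2R(v,e_b,w,e_a)+2R(e_a,e_b,w,v),
\]
where $R$ is the curvature of $g_0$. By \eqref{curv} this equals $\sum_\beta|\beta(e_b)v_\beta-\beta(e_a)w_\beta|^2$. The remaining terms are $O(t_j^3)$.

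We divide by $t_j^2$ and integrate. By \eqref{Cj}, $C_j/t_j$ converges weakly in $L^2$ to $dS$. Therefore
\begin{equation}\label{lower}
\begin{split}
\liminf_{j\to\infty}\ t_j^{-2}\int_F\sec_{g_j}(\varepsilon_a,\varepsilon_b)\ \geq\ &-2\int_F\langle dS(e_a,e_b,e_b),v\rangle+2\int_F\langle dS(e_a,e_b,e_a),w\rangle\\
&-\sum_\beta\int_F|\beta(e_b)v_\beta-\beta(e_a)w_\beta|^2.
\end{split}
\end{equation}
Since $0\leq\sec_{g_j}(\varepsilon_a,\varepsilon_b)\leq\kappa_j$, the left-hand side is at most $1$ by \eqref{upper}.

Suppose that $e_a\in\ker\beta$, and take $v=0$ and $w$ a section of $\nu_\beta$. The right-hand side of \eqref{lower} is then linear in $w$. Being bounded above, it vanishes identically. As the basis was arbitrary and $dS(X,X,X)=0$, this proves \eqref{soft}.

Now choose smooth sections $w_1,\dots,w_r$ of $\nu$. Apply \eqref{lower} with $v=w_a$ and $w=w_b$, and sum over all ordered pairs $a\neq b$. We have
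\[
\sum_{a,b}|\beta(e_b)w_{a,\beta}-\beta(e_a)w_{b,\beta}|^2\leq2|\beta|^2\sum_a|w_{a,\beta}|^2.
\]
Together with \eqref{upper} this yields
\[
\|S\|^2-\|\tr S\|^2\geq-4\sum_a\int_F\langle\rho(S)(e_a),w_a\rangle-2\sum_{a,\beta}|\beta|^2\|w_{a,\beta}\|^2.
\]
Letting $w_{a,\beta}$ tend in $L^2$ to $-|\beta|^{-2}\rho(S)_\beta(e_a)$, we obtain \eqref{stiff}.
\end{proof}

What is left is a linear problem on $F$.

\begin{prop}\label{linear}
Let $S$ be an $H^1$-section of $\mathrm{Sym}^2\fa^*\otimes\nu$ satisfying \eqref{constraints}, \eqref{soft} and \eqref{stiff}. Then $S=0$.
\end{prop}
\begin{proof}
Choose orthonormal bases of the spaces $\fp_\beta$. Then $S$ is an orthogonal sum of terms $s\otimes e^{i\lambda}\bar v$, where $v\in\fp_\beta$ is a basis vector, $\lambda\in\beta+\Lambda^*$, and $s$ is a complex symmetric bilinear form on $\fa$. Conditions \eqref{constraints} and \eqref{soft} hold term by term, and the latter becomes
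\begin{equation}\label{softmode}
\lambda(X)\,s(X,Y)=\lambda(Y)\,s(X,X)\qquad\text{for }X\in\ker\beta,\ Y\in\fa.
\end{equation}
The corresponding coefficient of $\rho(S)$ is $\rho=i\big((\tr s)\lambda-s(\lambda,\cdot)\big)$. By Parseval's identity, \eqref{stiff} says that the sum over all terms of
\[
D:=\frac{2}{|\beta|^2}|\rho|^2-|s|^2+|\tr s|^2
\]
is non-positive. It therefore suffices to show that $D>0$ whenever $s\neq0$.

Suppose first that $\lambda=c\beta$. If $|c|\leq1$, then $s=0$ by \eqref{constraints} and Lemma \ref{modes} b). So let $|c|>1$. Taking $Y=e_\beta$ in \eqref{softmode}, we see that $s$ vanishes on $\ker\beta\times\ker\beta$. The first condition in \eqref{constraints} gives $\tr s=0$, hence also $s(e_\beta,e_\beta)=0$. Thus $s=e_\beta\otimes\xi+\xi\otimes e_\beta$ with $\xi\perp\beta$. Then $\rho=-ic|\beta|\xi$ and $|s|^2=2|\xi|^2$, so that
\begin{equation}\label{parallelcase}
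D=2(c^2-1)|\xi|^2.
\end{equation}
This is positive unless $s=0$.

Now suppose that $\lambda\notin\R\beta$. The vectors $X\in\ker\beta$ with $\lambda(X)\neq0$ are dense in $\ker\beta$, and for these \eqref{softmode} shows that $s(X,\cdot)$ is a multiple of $\lambda$. Hence $s(X,\cdot)=q(X)\lambda$ for all $X\in\ker\beta$, with $q$ linear. The symmetry of $s$ forces $q=x\lambda|_{\ker\beta}$ for some $x\in\C$. The form $s-x\,\lambda\otimes\lambda$ then has $\ker\beta$ in its kernel, and so
\[
s=x\,\lambda\otimes\lambda+y\,\beta\otimes\beta,\qquad x,y\in\C.
\]
Put $A=|\lambda|^2|\beta|^2-\langle\lambda,\beta\rangle^2>0$. We compute
\[
\rho=iy\big(|\beta|^2\lambda-\langle\lambda,\beta\rangle\beta\big),\qquad|\rho|^2=|y|^2|\beta|^2A,\qquad|\tr s|^2-|s|^2=2A\operatorname{Re}(x\bar y).
\]
It follows that
\[
D=2A\big(|y|^2+\operatorname{Re}(x\bar y)\big).
\]
If $|\lambda|>|\beta|$, then \eqref{constraints} gives $\tr s=0$. Thus $x=-y|\beta|^2/|\lambda|^2$ and
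\[
D=2A|y|^2\big(1-|\beta|^2/|\lambda|^2\big).
\]
If $|\lambda|\leq|\beta|$, then \eqref{constraints} gives $0=\tr s-s(e_\beta,e_\beta)=x\big(|\lambda|^2-\lambda(e_\beta)^2\big)$. Thus $x=0$ and $D=2A|y|^2$. In both cases $D>0$ unless $s=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If no $\epsilon>0$ forced $B(g,u_g)$ to vanish, there would be a sequence $(g_j,\Gamma_j)$ as above. The limit $S$ of Proposition \ref{limit} would have norm $1$, whereas Propositions \ref{tilt} and \ref{linear} give $S=0$. So for small $\epsilon$ the torus $F_{u_g}$ is totally geodesic. Its induced metric has non-negative sectional curvature, and is therefore flat by Bochner's theorem.
\end{proof}

\begin{rem}\label{limits}
Equation \eqref{parallelcase} shows why the resonant fields must be removed. One has $D<0$ for parallel fields ($c=0$) and $D=0$ for Killing fields ($c=\pm1$). Both kinds are present for the round $S^2\times S^2$, and there the conclusion of Theorem \ref{main} fails for trivial $\Gamma$ by \cite{BQ}. The last step in the proof of Proposition \ref{linear} explains the term $\Pi$. With the condition $\tr s=0$ in its place, modes with $\lambda\notin\R\beta$ and $|\lambda|<|\beta|$ would have $D<0$.
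\end{rem}

\section{The Local Hopf Problem}\label{sec4}
\subsection{Regular Isometries}

Choose a maximal abelian subalgebra $\ft_\fm\subset\fm$. Then $\ft=\ft_\fm\oplus\fa$ is the Lie algebra of a maximal torus $T\subset G$. The subgroup $\exp\ft_\fm$ fixes $F$ pointwise and $\exp\fa$ translates it, so $T$ acts on $F$ by translations. An element $\gamma\in G$ is called \emph{regular} if the fixed space of $\Ad\gamma$ in $\fg$ is abelian. For $\gamma\in T$ this means that the fixed space is $\ft$.

\begin{lemma}\label{regK}
A regular element $\gamma\in T$ fixes no non-zero element of $\K$.
\end{lemma}
\begin{proof}
The isomorphism in Lemma \ref{modes} a) is $T$-equivariant. It identifies $\K$ with the orthogonal complement of $\fm\oplus\fa$ in $\fg$. This complement meets $\ft$ trivially.
\end{proof}

\begin{theorem}\label{regular}
Let $(M,g_0)$ be a compact simply connected symmetric space of rank $r\geq2$ whose root system has no component of type $C$ or $BC$. There is an $\epsilon>0$ such that the following holds for every metric $g$ with $\|g-g_0\|_{C^2}<\epsilon$ which is invariant under some regular element of $G$: either $g$ has a plane of negative curvature, or it contains a totally geodesic flat $r$-torus. In particular, $g$ does not have positive sectional curvature.
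\end{theorem}
\begin{proof}
After pulling back $g$ by an element of $G$, we may assume that the regular element $\gamma$ lies in $T$. This does not change $\|g-g_0\|_{C^2}$. By Lemma \ref{modes} c) and Lemma \ref{regK}, the group generated by $\gamma$ fixes no non-zero resonant field. Now apply Theorem \ref{main}.
\end{proof}

Metrics on a quotient lift to invariant metrics on $M$, so we obtain the following answer to the local Hopf problem.

\begin{cor}\label{quotients}
Let $M$ be as in Theorem \ref{regular}, and let $\Gamma$ be a finite group of isometries which acts freely and contains a regular element of $G$. Then the locally symmetric metric on $\Gamma\backslash M$ has a $C^2$-neighbourhood containing no metric of positive sectional curvature. Every non-negatively curved metric in this neighbourhood contains an immersed totally geodesic flat $r$-torus.
\end{cor}

\begin{rem}
The Killing fields of $\Gamma\backslash M$ form the subalgebra of $\fg$ fixed by $\Gamma$. Thus, for a cyclic group $\Gamma\subset G$, the hypothesis says exactly that these Killing fields commute. In this case Cheeger deformations along the centralizing torus produce further non-negatively curved metrics in the neighbourhood. None of them is a limit of positively curved metrics.
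\end{rem}

On $M$ itself, the uniformity of $\epsilon$ restricts the isometry group of any positively curved approximation.

\begin{cor}\label{ebin}
Let $M$ be as in Theorem \ref{regular}. Then $g_0$ has a $C^\infty$-neighbourhood in which the isometry group of each positively curved metric is conjugate, by a diffeomorphism, to a group of isometries of $g_0$ containing no regular element of $G$.
\end{cor}
\begin{proof}
By Ebin's slice theorem \cite{Ebin}, for every $g$ sufficiently $C^\infty$-close to $g_0$ there is a diffeomorphism $\psi$ such that $\|\psi^*g-g_0\|_{C^2}<\epsilon$ and every isometry of $\psi^*g$ is an isometry of $g_0$. Apply Theorem \ref{regular} to $\psi^*g$.
\end{proof}

\subsection{Quotients of Odd Dimension}

In even dimensions, Synge's theorem already excludes positive curvature on orientable quotients with $\Gamma\neq1$. We therefore turn to odd dimensions, where no assumption on the root system is needed to find examples.

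\begin{theorem}\label{odd}
Let $M$ be an irreducible compact simply connected symmetric space of odd dimension and rank at least two. For every sufficiently large prime $p$ there is an orientable locally symmetric manifold covered by $M$, with fundamental group $\Z_p$, whose metric is not a $C^2$-limit of metrics of positive sectional curvature.
\end{theorem}
\begin{proof}
We first claim that $T$ fixes no non-zero resonant field. For $\K$ this follows from Lemma \ref{regK}. Among the spaces of type $C$ or $BC$, only the groups $\Sp(n)$ can have odd dimension and higher rank. For all other $M$ we have $\Par=0$ by Lemma \ref{modes} c). For $M=\Sp(n)$, the group $\exp\ft_\fm$ is a maximal torus of $\Sp(n)$ acting by conjugation, and it fixes no non-zero vector of $\nu_o$. A parallel field is determined by its value at $o$, so the claim follows.

Consequently, the elements of $T$ which fix a non-zero resonant field lie in finitely many proper closed subgroups, namely the kernels of the weights of $T$ on $\K\oplus\Par$.

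Next, $\dim M\equiv\rk G-\rk K\pmod 2$, so $\rk K<\rk G=:l$. Let $T'\subset T$ be a conjugate of a maximal torus of $K$. An element of $T$ with a fixed point in $M$ is conjugate to an element of the connected group $K$. It therefore lies in one of the finitely many images of $T'$ under the Weyl group of $G$, and these are proper subgroups of $T$ as well.

The equation $\gamma^p=1$ has $p^l$ solutions in $T$, but only $O(p^{l-1})$ in a given proper closed subgroup. For large $p$ there is thus an element $\gamma$ of order $p$ outside all the subgroups above. Each non-trivial power of $\gamma$ generates the same group $\Gamma$, so $\Gamma$ acts freely. It preserves the orientation because $G$ is connected. Theorem \ref{main} applies to the lift of any non-negatively curved metric on $\Gamma\backslash M$ close to the locally symmetric one, and produces a flat plane.
\end{proof}

\subsection{The Wu Manifold}

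The irreducible compact symmetric space of higher rank and smallest dimension is the Wu manifold $W=\SU(3)/\SO(3)$. It is a rational homology $5$-sphere with root system $A_2$. Its isometry group is generated by $G=\SU(3)$ and the geodesic symmetry at $o$. An element of $\SU(3)$ is regular if and only if its eigenvalues are distinct.

\begin{theorem}\label{wu}
Let $N=\Gamma\backslash W$ be a closed manifold locally isometric to $W$. Suppose that $\Gamma$ is not conjugate to a subgroup of the circle
\[
Z=\{\diag(z,z,z^{-2}):|z|=1\},
\]
or equivalently that the Killing fields of $N$ commute. Then no metric $C^2$-close to the locally symmetric metric of $N$ has positive sectional curvature.
\end{theorem}
\begin{proof}
An isometry outside $G$ reverses the orientation. It has Lefschetz number $2$ and hence a fixed point. An involution in $\SU(3)$ is conjugate to $\diag(-1,-1,1)\in\SO(3)$, so it has a fixed point too. Thus $\Gamma$ is a subgroup of $\SU(3)$ of odd order.

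Assume that $\Gamma$ has no regular element. Then each non-central $\gamma\in\Gamma$ has exactly one simple eigenvalue, with eigenline $\ell_\gamma$. Suppose that $\ell_\gamma\neq\ell_\delta$ for two such elements. Both preserve the plane $\ell_\gamma+\ell_\delta$ and its orthogonal complement. A group of odd order has no irreducible complex representation of degree two, so in a suitable unitary basis
\[
\gamma=\diag(z,z,z^{-2}),\qquad\delta=\diag(w,w^{-2},w),\qquad z^3\neq1\neq w^3.
\]
Since $\gamma\delta$ and $\gamma\delta^{-1}$ both have a repeated eigenvalue, we get $z^3=w^3$ and $z^3=w^{-3}$. Hence $z^6=1$, and as $z$ has odd order, $z^3=1$. This is a contradiction. So all the lines $\ell_\gamma$ coincide, and $\Gamma$ is conjugate to a subgroup of $Z$.

Under the hypothesis of the theorem, $\Gamma$ therefore contains a regular element. The Killing fields of $N$ then commute, and Corollary \ref{quotients} applies. If instead $\Gamma\subset Z$, the Killing fields of $N$ include $\mathfrak{su}(2)$. This proves the stated equivalence.
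\end{proof}

For an explicit example, let $\zeta=e^{2\pi i/7}$ and $\gamma=\diag(\zeta,\zeta^2,\zeta^4)$. Every element of $\SO(3)$ has the eigenvalue $1$, and no non-trivial power of $\gamma$ does. So $\gamma$ generates a free action of $\Z_7$, and it is regular. The quotient $\Z_7\backslash\SU(3)/\SO(3)$ is an orientable, locally irreducible $5$-manifold of non-negative sectional and positive Ricci curvature. Every metric on it which is $C^2$-close to the locally symmetric one has a plane of non-positive curvature.

\begin{thebibliography}{GFL2}

\bibitem[Ber]{Ber} M.~Berger, \emph{Trois remarques sur les vari\'et\'es riemanniennes \`a courbure positive}, C. R. Acad. Sci. Paris S\'er. A-B \textbf{263} (1966), A76--A78.

\bibitem[BDS]{BDS} J.-P.~Bourguignon, A.~Deschamps, P.~Sentenac, \emph{Conjecture de H. Hopf sur les produits de vari\'et\'es}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{5} (1972), 277--302.

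\bibitem[BH]{BH} S.~Brendle, P.~K.~Hung, \emph{A metric on $S^2\times S^2$ with positive sectional curvature}, arXiv:2608.19068.

\bibitem[BQ]{BQ} D.~Burago, H.~Qiu, \emph{Rigidity and positive curvature near product metrics on $S^2\times S^2$}, arXiv:2612.00394.

\bibitem[Eb]{Ebin} D.~G.~Ebin, \emph{The manifold of Riemannian metrics}, Proc. Sympos. Pure Math. \textbf{15}, Amer. Math. Soc., 1970, 11--40.

\bibitem[GL]{GL} M.~Gromov, H.~B.~Lawson, \emph{Spin and scalar curvature in the presence of a fundamental group. I}, Ann. of Math. (2) \textbf{111} (1980), 209--230.

\bibitem[GFL1]{GFL1} S.~Guo, E.~X.~Fang, J.~Lu, \emph{A metric with positive sectional curvature on $S^2\times S^3$}, arXiv:2608.22133.

\bibitem[GFL2]{GFL2} S.~Guo, E.~X.~Fang, J.~Lu, \emph{A metric with positive sectional curvature on $S^3\times S^3$}, arXiv:2609.11980.

\bibitem[Hel]{Hel} S.~Helgason, \emph{Differential Geometry, Lie Groups, and Symmetric Spaces}, Academic Press, 1978.

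\bibitem[LP]{LP} X.~Li, P.~Petersen, \emph{Positive sectional curvature on $S^7\times S^7$ and Riemannian submersions onto a factor}, arXiv:2612.08416.

\bibitem[Per]{Min} \emph{Persistence of minimal tori near the round product $S^2\times S^2$}, arXiv:2612.16962.

\bibitem[SY]{SY} R.~Schoen, S.-T.~Yau, \emph{On the structure of manifolds with positive scalar curvature}, Manuscripta Math. \textbf{28} (1979), 159--183.

\bibitem[Str]{Str} M.~Strake, \emph{Curvature increasing metric variations}, Math. Ann. \textbf{276} (1987), 633--641.

\bibitem[Syn]{Syn} J.~L.~Synge, \emph{On the connectivity of spaces of positive curvature}, Quart. J. Math. \textbf{7} (1936), 316--320.

\bibitem[Wil]{Wil} B.~Wilking, \emph{Nonnegatively and positively curved manifolds}, Surveys in Differential Geometry \textbf{11}, Int. Press, 2007, 25--62.

\end{thebibliography}

\end{document}
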